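\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathsf P}
\newcommand{\E}{\mathsf E}
\newcommand{\Q}{\mathsf Q}
\newcommand{\EQ}{\mathsf E_{\mathsf Q}}
\newcommand{\frC}{\mathfrak C}
\newcommand{\CL}{\mathcal L}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\capa}{cap}

\title[The lower tail of the cover time of tori]{The lower tail of the cover time of tori in dimensions $d\ge3$: the whole range and the second order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

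\begin{abstract}
We determine the lower tail of the cover time of $(\Z/N\Z)^d$, $d\ge3$, by simple random walk. For every $\gamma\in(0,1)$, the probability of covering the torus in a fraction $\gamma$ of the expected time is $\exp(-(1+o(1))N^{d(1-\gamma)})$. This was known for $\gamma>\frac{d+2}{2d}$. We also find the second term of the exponent, which shows that the probability itself is asymptotic to $\exp(-N^{d(1-\gamma)})$ exactly when $\gamma>1-\frac1{2g(0)}$, where $g$ is Green's function on $\Z^d$. The expansion is uniform down to times that are a large multiple of the volume. At time $uN^d$ with $u>1$ fixed, we prove that the exponential rate of decay exists and is convex in $u$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The time that a random walk needs to visit all sites of a discrete torus is one of its most studied extremal statistics. For $d\ge3$ the leading order is classical \cite{AF}, and Belius \cite{Bel} showed that the fluctuations are of Gumbel type. For $d=2$ the leading order was found in \cite{DPRZ}, and limit laws have appeared only recently \cite{DRZ,Zhou}. The sites still unvisited at a fraction of the cover time are called late points. For $d\ge3$, Pr\'evost, Rodriguez and Sousi \cite{PRS} have described their law in detail.

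This article concerns the probability that the torus is covered too early. Fix $d\ge3$. Let $X$ be the discrete-time simple random walk on $\T_N=(\Z/N\Z)^d$ with uniform starting point, $\P$ its law, and $\frC_N$ its cover time. With $g$ Green's function on $\Z^d$ and $g_0=g(0)$, put
\[
t_{\rm cov}=g_0N^d\log N^d\sim\E\frC_N,\qquad U_{\gamma,N}=\{\frC_N\le\gamma t_{\rm cov}\}.
\]
Upper bounds on $\P(U_{\gamma,N})$ with the right power of $N$ go back to \cite{GH,CGPV}. Li, Shi and Xu \cite{LSX} proved that $\P(U_{\gamma,N})=\exp(-N^{d(1-\gamma)+o(1)})$ for all $\gamma\in(0,1)$, and that
\begin{equation}\label{eq:LSX}
\log\P(U_{\gamma,N})\sim-N^{d(1-\gamma)}
\end{equation}
for $\gamma\in(\frac{d+2}{2d},1)$. Their proof uses a coupling with random interlacements. They point out that a better coupling would reach $\gamma>2/d$, and that smaller $\gamma$ call for another method. For interlacements the analogue of \eqref{eq:LSX} is in fact false below $2/d$. Li and Shi \cite{LS} analyse that transition and ask about its counterpart on the torus. At times of order $N^d$, covering is exponentially unlikely \cite{BGM,DK}, and \cite{LSX} mentions the rate as a hard problem.

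\medskip
Our main result covers all times from a large multiple of $N^d$ to beyond $t_{\rm cov}$. Set
\[
\kappa=\frac{2g_0}{2g_0-1}\in(1,2),\qquad \gamma_*=\frac1\kappa=1-\frac1{2g_0}.
\]

\begin{theorem}\label{thm:main}
There are $u_0,c,C>0$ such that for all $N$ and all $u\in[u_0,\,2g_0\log N^d]$,
\[
\Big|\log\P(\frC_N\le uN^d)+N^de^{-u/g_0}-dN^de^{-\kappa u/g_0}\Big|\le Ce^{-cu}\big(1+N^de^{-\kappa u/g_0}\big).
\]
\end{theorem}

The choice $u=\gamma g_0\log N^d$ gives the following.

\begin{cor}\label{cor:gamma}
For every $\gamma\in(0,1)$,
\[
\log\P(U_{\gamma,N})=-N^{d(1-\gamma)}+(d+o(1))N^{d(1-\gamma/\gamma_*)}+o(1).
\]
In particular \eqref{eq:LSX} holds for all $\gamma\in(0,1)$, and
\[
\lim_{N\to\infty}e^{N^{d(1-\gamma)}}\,\P(U_{\gamma,N})=
\begin{cases}1,&\gamma>\gamma_*,\\ e^d,&\gamma=\gamma_*,\\ \infty,&\gamma<\gamma_*.\end{cases}
\]
\end{cor}

Thus the torus has no transition at $\gamma=2/d$. The second term is the expected number of pairs of adjacent late points. The value $\gamma_*$ is the threshold $\alpha_*$ of \cite{PRS} at which such pairs disappear.

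For $u<1$ and large $N$, the torus cannot be covered by time $uN^d$. For $u>1$ we have:

\begin{theorem}\label{thm:linear}
The limit $I(u)=-\lim_{N\to\infty}N^{-d}\log\P(\frC_N\le uN^d)$ exists for every $u>1$. The function $I$ is positive, convex and strictly decreasing, and
\[
I(u)=e^{-u/g_0}-\big(d+O(e^{-cu})\big)e^{-\kappa u/g_0}\qquad\text{as }u\to\infty.
\]
\end{theorem}

\subsection{Proof overview and discussion}
Let $p=e^{-u/g_0}$, the approximate density of late points, and suppose first that $p$ is polynomially small in $N$. We record the position of the walk every $\ell$ steps, where $\ell$ is a small power of $1/p$, and call this record the \emph{skeleton}. Given the skeleton, the walk consists of independent short bridges. The events that individual sites are late then have a finite range of dependence, so the Lov\'asz local lemma and Suen's inequality apply. They show that the conditional probability of covering is about $\exp(-\sum p_x+\sum p_{xy})$, where $p_x$ and $p_{xy}$ are the conditional probabilities that a site or a nearby pair is late. The lower bound follows by Jensen's inequality.

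For the upper bound, we must show that an atypical skeleton cannot lower $\sum p_x$ by enough to repay its cost. There are three steps.

\smallskip\noindent\textbf{Step 1.} The law of the skeleton conditioned on covering is translation invariant. Its relative entropy is therefore spread evenly over the torus, and the mean local time at every site is exactly $u$.

\smallskip\noindent\textbf{Step 2.} In a box $B$ of side slightly below $p^{-1/2}$ (or the whole torus, if that is smaller), the average of $p_x$ is very close to $e^{-a_B/g_0}$, where $a_B$ is the average local time in $B$. The part of the error due to the conditioning is paid for by the entropy.

\smallskip\noindent\textbf{Step 3.} Since $a\mapsto e^{-a/g_0}$ is convex, moving local time between boxes does not help. This is the difference from interlacements, which can raise their intensity everywhere at once.

\smallskip
For shorter times, we cut the torus into cubes of side about $p^{-4}$ and compare each cube with a torus of that side. This also yields Theorem~\ref{thm:linear}.

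Several of these tools are borrowed. Skeletons are used in \cite{BBH} to study the Wiener sausage. Step 2 is a quantitative one-block estimate in the spirit of the entropy method of \cite{GPV}. The comparison of tori is a subadditivity argument of a classical kind. We do not obtain a formula for $I(u)$, and we do not treat $u=1$ or the third term in Theorem~\ref{thm:main}.

\subsection{Organization of this article}
Section~\ref{sec:prelim} gathers the tools and states Step 2 as Proposition~\ref{prop:key}. Assuming it, Sections~\ref{sec:upper} and~\ref{sec:lower} prove the upper and lower bounds when $p$ is polynomially small. Section~\ref{sec:key} proves Proposition~\ref{prop:key}. Section~\ref{sec:tiling} completes the proofs of both theorems.

Positive constants $c,C$ depend only on $d$ and may change between occurrences. Numbered constants are fixed.

\section{Notation and preliminaries}\label{sec:prelim}

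We write
\[
n=N^d,\qquad t=un,\qquad p=e^{-u/g_0},\qquad \CL=\T_N\setminus\{X_s:s\le t\}.
\]
The $\ell^\infty$-distance from $x$ to the origin is $|x|$, and $\br x=1+|x|$. The transition matrix of the walk is $P$, its law from $y$ is $\P_y$, and $H_F=\inf\{s\ge0:X_s\in F\}$. Functions on $\T_N$ also act as convolution operators, and $\nabla$ is any nearest-neighbour difference. Sets of small diameter in $\T_N$ are identified with subsets of $\Z^d$.

Recall that $\capa\{x\}=1/g_0$ and $\capa\{x,y\}=2/(g_0+g(x-y))$. We have $g(e_1)=g_0-1$, and $\sup_{|z|_1\ge2}g(z)<g(e_1)$ by \cite[Lemma 2.1]{PRS}. Hence there is $\kappa'\in(\kappa,2]$ such that
\begin{equation}\label{eq:cap}
g_0\capa\{x,y\}=\kappa\ \text{ if }|x-y|_1=1,\qquad g_0\capa\{x,y\}\in[\kappa',2]\ \text{ if }|x-y|_1\ge2.
\end{equation}

\subsection{Green's functions and late points}
Let $g_N$ be the mean-zero function on $\T_N$ with $(I-P)g_N=\delta_0-1/n$. We use the standard estimates
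\begin{equation}\label{eq:gN}
|\nabla^jg_N(y)|\le C\br y^{2-d-j}\ \ (j=0,1,2),\qquad |g_N(0)-g_0|\le CN^{2-d},\qquad g_N\ge-CN^{2-d}.
\end{equation}
They come from integrating the continuous-time heat kernel minus $1/n$, with Gaussian bounds up to time $N^2$ and the Fourier expansion afterwards.

\begin{lemma}\label{lem:G}
Let $\ell\le N$ be odd and $K=\sum_{s<\ell}P^s$. Then $K$ is invertible, and $G=K^{-1}g_N$ satisfies $(I-P^\ell)G=\delta_0-1/n$ and
\[
|\nabla^jG(y)|\le C\ell^C\br y^{2-d-j}\ \ (j=0,1,2),\qquad |G(y)-\delta_0(y)|\le C\ell^{-d/2}.
\]
\end{lemma}

\begin{proof}
Since $\ell$ is odd, $K$ has spectrum in $[\frac12,\ell]$. In the series $K^{-1}=\ell^{-1}\sum_{i\ge0}(I-K/\ell)^i$, the $i$-th power has range at most $i\ell$ and norm at most $e^{-i/(2\ell)}$. So $|K^{-1}(y)|\le2e^{-|y|/(2\ell^2)}$, and the first bound follows from \eqref{eq:gN}. The identity holds because $I-P^\ell=K(I-P)$.

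For the second bound, let $\lambda_\theta=d^{-1}\sum_i\cos\theta_i$ be the eigenvalues of $P$. The Fourier coefficient of $G-\delta_0$ is $-1$ at $\theta=0$. Elsewhere it has modulus
\[
\frac{|\lambda_\theta|^\ell}{1-\lambda_\theta^\ell}\le|\lambda_\theta|^\ell\Big(1+\frac{C}{\ell|\theta|^2}\Big).
\]
As $1-|\lambda_\theta|$ is quadratic near $0$ and $(\pi,\dots,\pi)$, the average over $\theta$ is at most $C\ell^{-d/2}$.
\end{proof}

\begin{lemma}\label{lem:late}
If $c\log N\le u\le C\log N$, then for all $x$ and all $y$ with $1\le|x-y|_1\le2$,
\[
\P(x\in\CL)\le(1+CuN^{2-d})p,\qquad \P(x,y\in\CL)=\big(1+O(N^{-1/3})\big)e^{-u\capa\{x,y\}}.
\]
\end{lemma}

\begin{proof}
The second estimate is contained in \cite[Lemma 6.1]{PRS}; see \cite[Lemma 1.7]{LSX} for this range of $u$. For the first, let $f(y)=\E_yH_0=n(g_N(0)-g_N(y))$. Off the origin, $f>0$ and $Pf=f-1\le(1-1/\max f)f$. So the symmetric matrix $P$ restricted to $\T_N\setminus\{0\}$ has norm at most $1-1/\max f$, and $\P(H_0>t)\le e^{-\lfloor t\rfloor/\max f}$. Finally $\max f\le n(g_0+CN^{2-d})$ by \eqref{eq:gN}.
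\end{proof}

\subsection{Rare events with local dependence}
A graph on the indices of a finite family of events is a \emph{dependency graph} if any two disjoint subfamilies with no edge between them are independent.

\begin{lemma}\label{lem:LLL}
Let events $A_i$ of probability at most $\bar q$ have a dependency graph with degrees at most $D$, where $D\ge1$ and $D\bar q\le\frac14$. Put $\mu=\sum_i\P(A_i)$ and $\Delta=\sum_{\text{edges }\{i,j\}}\P(A_i\cap A_j)$. Then
\[
\exp\big(-(1+CD\bar q)\mu\big)\le\P\Big(\bigcap_iA_i^c\Big)\le\exp\big(-\mu+\Delta e^{2D\bar q}\big).
\]
\end{lemma}

\begin{proof}
The upper bound is Janson's version of Suen's inequality \cite[Theorem 2]{Jan}. The local lemma \cite[Lemma 5.1.1]{AS} gives the lower bound $\prod_i(1-x_i)$ whenever $x_i\in[0,1)$ and $\P(A_i)\le x_i\prod_{j\sim i}(1-x_j)$ for all $i$. Take $x_i=(1+4D\bar q)\P(A_i)$.
\end{proof}

\subsection{The skeleton}
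From here to the end of Section~\ref{sec:key}, we assume that $N$ is large and
\begin{equation}\label{eq:poly}
n^{-2}\le p\le N^{-1/9}.
\end{equation}
Let $\ell$ be the least odd integer above $p^{-\varepsilon}$, where $\varepsilon=\varepsilon(d)>0$ is small and is chosen last. We write $A\lesssim B$ if $A\le\ell^CB$, with $C$ \emph{independent of} $\varepsilon$. Constants and powers of $\log N$ are $\lesssim1$. A probability is \emph{overwhelming} if it is at least $1-e^{-\ell^c}$. This property survives the intersection of $N^C$ events.

Our goal under \eqref{eq:poly} is
\begin{equation}\label{eq:goal}
-\log\P(\frC_N\le t)=np-dnp^\kappa+O\big(\ell^{-1/50}(1+np^\kappa)\big),
\end{equation}
which is Theorem~\ref{thm:main} in this range. Rounding $t$ up or down to a multiple of $\ell$ changes the main terms by $O(p\ell)$. By monotonicity we may therefore assume $t=m\ell$ with $m$ an integer.

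Let $\zeta=\min\{2,d/2\}$ and $Z=np^\zeta$. Then $\kappa<\zeta$. For $d=3$ this inequality says $g_0>3/2$, which holds as $g_0=1.516\ldots$ by \cite{Wat}. Call a quantity \emph{negligible} if it is $\lesssim np^{\kappa'}+Z+Z^{1/2}$. Since $\ell^CZ^{1/2}\le\ell^{2C+1}Z+\ell^{-1}$, such a quantity is $O(\ell^{-1}(1+np^\kappa))$ once $\varepsilon$ is small. Note that
\begin{equation}\label{eq:negl}
np^2,\quad N^2p\quad\text{and}\quad N^{d/2}p\quad\text{are negligible.}
\end{equation}
Indeed $np^2\le Z$, and the larger of the other two is $Z^{2/3}$ if $d=3$ and $Z^{1/2}$ if $d\ge4$.

The skeleton is $Y=(Y_j)_{0\le j\le m}$ with $Y_j=X_{j\ell}$. For $F\subset\T_N$ let
\[
q_F(y,y')=\P_y(H_F>\ell\mid X_\ell=y'),\qquad p_F=\P(F\subset\CL\mid Y)=\prod_{i<m}q_F(Y_i,Y_{i+1}).
\]
We abbreviate $q_x$, $p_x$ and $p_{xy}$. Given $Y$, the event $\{x\in\CL\}$ involves only the bridges that start within distance $\ell$ of $x$. So joining sites at distance at most $2\ell$ gives a conditional dependency graph. Let $\mathcal N_x$ consist of $\{x\}$ and the pairs $\{x,y\}$ with $0<|x-y|\le2\ell$.

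For a box $B$, let $\nu_B$ be the uniform probability on $B$, and put
\[
k_B=K\nu_B,\qquad a_B=\sum_{i<m}k_B(Y_i).
\]
Since $k_B$ has total mass $\ell$, the mean of $a_B$ is $u$ under any translation-invariant law of $Y$.

\begin{prop}\label{prop:key}
Let $\Q$ be a translation-invariant law of $Y$, with finite relative entropy $n\eta$ with respect to its law under $\P$. Let $\ell^{10}\le r\le N$ and $\sigma=(1+r^{4-d})^{1/2}$, and let $B$ be a box with sides in $[r/3,r]$. There are an event $\CG_B\subset\{a_B\le2u\}$ and a set $B'\subset B$, empty off $\CG_B$, both determined by $Y$, such that:
\begin{enumerate}
\item[(a)] $\Q(\CG_B^c,\ a_B\le2u)\le\ell^{-1}\EQ(a_B-2u)_++e^{-\ell^c}$;
\item[(b)] $p_F\le(1+3\ell^{-1/50})e^{-\capa(F)a_B}$ for all $x\in B'$ and $F\in\mathcal N_x$;
\item[(c)] $\displaystyle\EQ\Big[\Big|1-\frac1{|B|}\sum_{x\in B'}p_xe^{a_B/g_0}\Big|;\ \CG_B\Big]\lesssim r^{2-d}+r^{-d/2}+\sigma\sqrt\eta+r^2\eta$;
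\item[(d)] if $\eta=0$, then $B'=B$ on $\CG_B$.
\end{enumerate}
The constants do not depend on $\Q$, $r$ or $B$.
\end{prop}

\section{Proof of the upper bound in Theorem \ref{thm:main}}\label{sec:upper}

We bound $\P(\frC_N\le t)$ from above under \eqref{eq:poly}, assuming Proposition~\ref{prop:key}. Let $\Q$ be the law of $Y$ given $\{\frC_N\le t\}$. It is translation invariant, with density $\P(\frC_N\le t\mid Y)/\P(\frC_N\le t)$. Hence
\begin{equation}\label{eq:chain}
-\log\P(\frC_N\le t)=n\eta+\EQ\big[-\log\P(\frC_N\le t\mid Y)\big].
\end{equation}
Let $r\in[\ell^{10},N]$ be an integer, to be chosen. Partition $\T_N$ into boxes with sides in $[r/3,r]$ and apply Proposition~\ref{prop:key} to each. Put
\[
\bar p=u^2p,\qquad\pi_B=\min\{e^{-a_B/g_0},\bar p\},\qquad\theta_x=\pi_Be^{a_B/g_0}1\{x\in B'\}\in[0,1]\quad(x\in B).
\]

Given $Y$, mark each site $x$ independently with probability $\theta_x$. If the torus is covered, none of the events $\{x\text{ is late and marked}\}$ occurs. By (b), their conditional probabilities $\theta_xp_x$ are at most $2\bar p$. Since $\theta_x\theta_y\le\frac12(\theta_x^2+\theta_y^2)$, their pair sum satisfies
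\[
\Delta\le\frac12\sum_x\sum_{y:\,0<|y-x|\le2\ell}\theta_x^2p_{xy}.
\]
Let $x\in B'$ and $s=g_0\capa\{x,y\}\le2$. Then $\theta_x^2\le\theta_x^s$, so (b) gives $\theta_x^2p_{xy}\le(1+3\ell^{-1/50})\pi_B^s$. Lemma~\ref{lem:LLL} and \eqref{eq:cap} now yield, with $d'=d+C\ell^{-1/50}$,
\begin{equation}\label{eq:suen}
-\log\P(\frC_N\le t\mid Y)\ge\sum_B1_{\CG_B}\Big(\pi_B\sum_{x\in B'}p_xe^{a_B/g_0}-d'|B|\pi_B^\kappa\Big)-C\ell^dn\bar p^{\kappa'}.
\end{equation}

Next we use convexity. Let $\Phi(a)=e^{-a/g_0}-d'e^{-\kappa a/g_0}$, so that $\Phi(u)\le p$ and $\frac p{2g_0}\le-\Phi'(u)\le\frac p{g_0}$. We claim that
\begin{equation}\label{eq:tangent}
(\pi_B-d'\pi_B^\kappa)1\{a_B\le2u\}\ge\Phi(u)+\Phi'(u)(a_B-u)+\frac p{2g_0}(a_B-2u)_+.
\end{equation}
If $a_B>2u$, the right side is negative. If $e^{-a_B/g_0}>\bar p$, the left side is at least $\bar p/2$ and the right side is at most $p(1+u/g_0)$. Otherwise the claim holds because $\Phi$ is convex on $\{a:e^{-a/g_0}\le\bar p\}$.

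Take expectations in \eqref{eq:tangent}, using $\EQ a_B=u$. By (a), and since $\bar p/\ell\le p/(2g_0)$,
\[
\EQ\big[\pi_B-d'\pi_B^\kappa;\ \CG_B\big]\ge\Phi(u)-e^{-\ell^c}.
\]
Combining this with \eqref{eq:chain}, \eqref{eq:suen} and (c), we obtain
\[
-\frac1n\log\P(\frC_N\le t)\ge\eta+\Phi(u)-\ell^{C_1}\Big(p^{\kappa'}+pr^{2-d}+pr^{-d/2}+p\sigma\sqrt\eta+pr^2\eta\Big),
\]
where $C_1$ does not depend on $r$ or $\varepsilon$. Choose
\[
r=\min\big\{N,\ \lfloor(2\ell^{C_1}p)^{-1/2}\rfloor\big\},
\]
which exceeds $\ell^{10}$ if $\varepsilon$ is small. Then $\ell^{C_1}pr^2\eta\le\eta/2$ and $\ell^{C_1}p\sigma\sqrt\eta\le\eta/2+\ell^{2C_1}p^2\sigma^2$. The terms containing $\eta$ are thus absorbed, and it remains to check that
\[
np\,r^{2-d}+np\,r^{-d/2}+np^2(1+r^{4-d})
\]
is negligible. If $r<N$, then $p^{-1/2}\lesssim r\le p^{-1/2}$, so the sum is $\lesssim n(p^{d/2}+p^{1+d/4}+p^2)\le3Z$. If $r=N$, then $N^2p\le1$, so the sum is at most $2N^2p+N^{d/2}p+np^2$, and \eqref{eq:negl} applies. This proves ``$\ge$'' in \eqref{eq:goal}.\qed

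\section{Proof of the lower bound in Theorem \ref{thm:main}}\label{sec:lower}

We still assume \eqref{eq:poly}. Apply Proposition~\ref{prop:key} to the unconditioned law of $Y$, with $r=N$ and $B=\T_N$. Here $a_B=u$ and $\eta=0$. By (a), (b) and (d), on an event $\CG$ of overwhelming probability we have $p_x\le2p$ for all $x$.

Order the sites arbitrarily. Let $A_x$ be the event that $x$ is late and no earlier neighbour of $x$ is late. By looking at the first late point, we see that $\CL$ is empty exactly when no $A_x$ occurs. Given $Y$, these events have a dependency graph with degrees at most $C\ell^d$. With $\mu(Y)=\sum_x\P(A_x\mid Y)$, Lemma~\ref{lem:LLL} and Jensen's inequality give
\[
\P(\frC_N\le t)\ge\E\big[e^{-(1+C\ell^dp)\mu(Y)};\ \CG\big]\ge\P(\CG)\exp\Big(-\frac{1+C\ell^dp}{\P(\CG)}\sum_x\P(A_x)\Big).
\]
The torus has $dn$ edges, and two neighbours of a site are at $\ell^1$-distance $2$. So Bonferroni's inequality, Lemma~\ref{lem:late} and \eqref{eq:cap} show that
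\[
\sum_x\P(A_x)\le(1+CuN^{2-d})np-(1-CN^{-1/3})dnp^\kappa+Cnp^{\kappa'}.
\]
The errors $\ell^dnp^2$ and $uN^2p$ are negligible by \eqref{eq:negl}. This proves ``$\le$'' in \eqref{eq:goal}.\qed

\section{Local equilibrium of the skeleton}\label{sec:key}

This section proves Proposition~\ref{prop:key}. We first measure how much entropy is spent near each site. Sites where little is spent have bounded occupation numbers around them and satisfy (b). We then prove (c) by two nested martingale estimates.

Fix $\Q$, $r$, $B$ and a site $x_B\in B$. Write $k=k_B$ and $\CF_j=\sigma(Y_0,\dots,Y_j)$, and let
\[
a(j)=\sum_{i<j}k(Y_i),\qquad p_F(j)=\prod_{i<j}q_F(Y_i,Y_{i+1}).
\]
Note that $0\le k\le C\ell r^{-d}$, and that $k$ is supported within distance $2r$ of any site of $B$. Throughout, $(y,y')$ denotes a pair with $P^\ell(y,y')>0$.

\subsection{Weights and martingales}
For $x\in B$ put
\[
\rho_x(y)=\br{y-x}^{1-d}\min\Big\{1,\frac r{\br{y-x}}\Big\},\qquad\omega(y)=\min\Big\{1,\frac r{\br{y-x_B}}\Big\}^d.
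\]
Then, for all $y$ and $z$,
\begin{gather}
\|\rho_x\|_1\lesssim r,\qquad\|\omega\|_1\lesssim r^d,\qquad\sum_{x\in B}\rho_x(y)\lesssim r\omega(y),\label{eq:sum1}\\
\sum_{x\in B}\rho_x(y)\br{x-z}^{2-d}\lesssim\omega(y),\qquad
\sum_{x,x'\in B}\rho_x(y)\rho_{x'}(y)\br{x-x'}^{2-d}\lesssim\sigma^2\omega(y)^2.\label{eq:sum2}
\end{gather}
For $|y-x_B|\le4r$, \eqref{eq:sum2} follows from $\sum_x\br{x-y}^{1-d}\br{x-z}^{2-d}\lesssim\br{y-z}^{3-d}$. For other $y$, use $\rho_x(y)\le Cr^{1-d}\omega(y)$.

\begin{lemma}\label{lem:corr}
Let $x\in B$. Let $\nu$ be a probability measure that is either supported within distance $3\ell$ of $x$, or uniform on a ball around $x$ of radius at most $r$. Then $\psi=G(\nu-k/\ell)$ satisfies $(I-P^\ell)\psi=\nu-k/\ell$ and
\[
|\psi(y)|\lesssim\br{y-x}^{2-d},\qquad|\psi(y')-\psi(y)|\lesssim\rho_x(y).
\]
\end{lemma}

\begin{proof}
Each of $\nu$ and $k/\ell$ is supported within some distance $R\le2r$ of $x$ and is pointwise $\lesssim R^{-d}$. Its convolution with $\br\cdot^{-b}$ is therefore $\lesssim\br{\cdot-x}^{-b}$ for $b=d-2$ and $b=d-1$. By Lemma~\ref{lem:G}, this gives the first bound, and the second for $|y-x|\le4r$. For other $y$, use that $\nu-k/\ell$ has total mass zero, and the bound on $\nabla^2G$.
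\end{proof}

Define the $\CF_i$-measurable variables
\[
b_i=\sum_{z}\big|\Q(Y_{i+1}=z\mid\CF_i)-P^\ell(Y_i,z)\big|.
\]
The chain rule for entropy and Pinsker's inequality give $\sum_i\EQ b_i^2\le2n\eta$. By translation invariance, for every function $w\ge0$,
\begin{equation}\label{eq:inv}
\EQ\sum_{i<m}w(Y_i)=\frac u\ell\|w\|_1,\qquad\EQ\sum_{i<m}b_i^2w(Y_i)\le2\eta\|w\|_1.
\end{equation}

\begin{lemma}\label{lem:mart}
Let $D_i(\cdot)$ be $\CF_i$-measurable functions with $P^\ell D_i(Y_i)=0$. Let $\|D_i\|$ be the maximum of $|D_i|$ on the support of $P^\ell(Y_i,\cdot)$, and suppose that $\|D_i\|\le N^C$. With overwhelming $\Q$-probability, for all $j\le m$,
\[
\Big|\sum_{i<j}D_i(Y_{i+1})\Big|\le\sum_{i<j}b_i\|D_i\|+\ell\Big(n^{-2}+\sum_{i<j}\|D_i\|^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
The conditional $\Q$-mean of $D_i(Y_{i+1})$ has modulus at most $b_i\|D_i\|$. Subtracting these means leaves a $\Q$-martingale with increments bounded by $2\|D_i\|$. Stop it just before $\sum\|D_i\|^2$ exceeds $V$. By Azuma's maximal inequality, its modulus stays below $\ell\sqrt{V/2}$ except with probability $2e^{-\ell^2/16}$. Take a union bound over the $O(\log N)$ relevant values $V=2^sn^{-2}$.
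\end{proof}

\subsection{Occupation numbers}
Let $R$ range over $1,2,4,\dots$, and let $\mathsf n_x(j,R)=\#\{i<j:|Y_i-x|\le R\}$. Define $T$ as the largest $j\le m$ such that
\[
a(j)\le2u\qquad\text{and}\qquad\mathsf n_{x_B}(j,R)\le\ell R^d\ \text{ for all }R\ge r.
\]
The conditions at time $j+1$ are $\CF_j$-measurable, so $\{T>j\}\in\CF_j$.

\begin{lemma}\label{lem:T}
$\Q(T<m,\ a_B\le2u)\le\ell^{-1}\EQ(a_B-2u)_+$.
\end{lemma}

\begin{proof}
On this event, $\mathsf n_{x_B}(m,R)>\ell R^d$ for some $R\in[r,2N]$. Each index counted contributes $\ell$ to $\sum_{|z|\le3R}a_{B+z}$. So the average of $(a_{B+z}-2u)_+$ over $|z|\le3R$ is at least $c\ell^2$. Apply Markov's inequality and translation invariance, and sum over the $O(\log N)$ values of $R$.
\end{proof}

For $x\in B$ put
\[
\Xi_x(j)=1+\max_RR^{-d}\mathsf n_x(j,R),\qquad\CE_x(j)=r\sum_{i<j}b_i^2\rho_x(Y_i),\qquad\beta_x(j)=\sum_{i<j}b_i\rho_x(Y_i).
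\]
The variable $\CE_x$ measures the entropy spent near $x$. By \eqref{eq:sum1} and \eqref{eq:inv},
\begin{equation}\label{eq:EE}
\EQ\CE_x(m)\lesssim r^2\eta.
\end{equation}
Summation over dyadic shells gives, for all $x,x'\in B$,
\begin{equation}\label{eq:shell}
\sum_{i<j}\rho_x(Y_i)\lesssim r\,\Xi_x(j),\qquad\sum_{i<j}\rho_x(Y_i)\rho_{x'}(Y_i)\lesssim\br{x-x'}^{2-d}\big(\Xi_x(j)+\Xi_{x'}(j)\big).
\end{equation}
(For the second bound, take the shells around whichever of $x,x'$ is closer to $Y_i$.) By Cauchy--Schwarz,
\begin{equation}\label{eq:beta}
\beta_x(j)^2\lesssim\CE_x(j)\,\Xi_x(j).
\end{equation}

\begin{lemma}\label{lem:occ}
With overwhelming $\Q$-probability, $\Xi_x(j)\lesssim1+\CE_x(j)$ for all $x\in B$ and $j\le T$.
\end{lemma}

\begin{proof}
For $R\ge r$ we have $\mathsf n_x(j,R)\le\mathsf n_{x_B}(j,2R)\lesssim R^d$. For $R<r$, let $\nu$ be uniform on the ball of radius $R$ around $x$, and let $\psi$ be as in Lemma~\ref{lem:corr}. Then
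\[
\sum_{i<j}\nu(Y_i)=\frac{a(j)}\ell+\psi(Y_0)-\psi(Y_j)+\sum_{i<j}\big(\psi(Y_{i+1})-P^\ell\psi(Y_i)\big).
\]
The first three terms are $\lesssim1$. By Lemma~\ref{lem:mart}, \eqref{eq:shell} and \eqref{eq:beta}, the last sum is $\lesssim\sqrt{\Xi_x(j)(1+\CE_x(j))}$. Maximizing over $R$ gives $\Xi_x(j)\lesssim\sqrt{\Xi_x(j)(1+\CE_x(j))}$.
\end{proof}

\subsection{Pointwise bounds on $p_F$}
We first show that truncating the hitting probabilities of the bridges loses little.

\begin{lemma}\label{lem:bridge}
For $F\in\mathcal N_x$, the function $h_F=\min\{1-q_F,\ell^{-1/10}\}$ satisfies
\[
\ell\big(\capa(F)-C\ell^{-1/30}\big)\le\sum_y\E_yh_F(y,Y_1)\le2(\ell+1).
\]
\end{lemma}

\begin{proof}
We may work on $\Z^d$. Without truncation, the sum is $\sum_y\P_y(H_F\le\ell)\le2(\ell+1)$. It is at least $\ell\capa(F)$, by a decomposition at the last visit to $F$. Since $1-q_F\le\sum_{z\in F}(1-q_z)$, the loss from truncation is at most
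\[
2\,\E_0\sum_z\big(1-q_z(0,Y_1)-\tfrac12\ell^{-1/10}\big)_+.
\]
Call $y'$ typical if $P^\ell(0,y')\ge\ell^{-d/2-1/20}$. Splitting at $|y'|=\sqrt\ell\log\ell$ shows that $Y_1$ is atypical with probability at most $C\ell^{-1/30}$. The sum over $z$ never exceeds $\ell+1$, so atypical $Y_1$ contribute at most $C\ell^{1-1/30}$. For typical $y'$, the bound $P^s\le Cs^{-d/2}$ gives
\[
1-q_z(0,y')\le\sum_{s\le\ell}\frac{P^s(0,z)P^{\ell-s}(z,y')}{P^\ell(0,y')}\le C\ell^{1/20}\big(g(z)+g(y'-z)\big).
\]
This is at most $C\ell^{1/20-1/6}\le\frac12\ell^{-1/10}$ unless $z$ is within distance $\ell^{1/(2d)}$ of $0$ or $y'$. There are at most $C\ell^{1/2}$ such $z$.
\end{proof}

\begin{lemma}\label{lem:point}
With overwhelming $\Q$-probability, for all $x\in B$, $F\in\mathcal N_x$ and $j\le T$,
\[
\log p_F(j)\le-\capa(F)a(j)+\ell^{-1/50}+\ell^C\beta_x(j).
\]
\end{lemma}

\begin{proof}
Let $\delta=\ell^{-1/20}$ and $v=h_F/\delta\le\delta$. Put $\bar v(y)=\E_yv(y,Y_1)$ and $V=\|\bar v\|_1\le3\ell/\delta$. The function $\bar v$ is supported within distance $3\ell$ of $x$. Let
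\[
\psi=(1-3\delta)\,G(\bar v-Vk/\ell),\qquad\Lambda=(1-5\delta)V/\ell.
\]
By the last bound in Lemma~\ref{lem:G}, $|\psi|\le\delta+CVr^{-d}+CV\ell^{-d/2}\le2\delta$. Using $e^{-v}\le1-(1-\delta)v$, we get
\begin{align*}
\E_y\big[e^{-v(y,Y_1)}(1-\psi(Y_1))\big]&\le1-P^\ell\psi(y)-(1-3\delta)\bar v(y)\\
&=1-\psi(y)-(1-3\delta)Vk(y)/\ell\le(1-\psi(y))e^{-\Lambda k(y)}.
\end{align*}
Hence
\[
S_j=(1-\psi(Y_j))\exp\Big(\Lambda a(j)-\sum_{i<j}v(Y_i,Y_{i+1})\Big)
\]
is a positive $\P$-supermartingale. As a function of $Y_{j+1}$, the ratio $S_{j+1}/S_j$ has oscillation $\lesssim\rho_x(Y_j)$. This follows from Lemma~\ref{lem:corr}, and from $\rho_x\gtrsim1$ on the support of $\bar v$. So $\EQ[S_{j+1}/S_j\mid\CF_j]\le1+\ell^Cb_j\rho_x(Y_j)$, and $S_je^{-\ell^C\beta_x(j)}$ is a $\Q$-supermartingale. With overwhelming probability it never exceeds $\exp(\ell^{1/40})$. In that case
\[
\log p_F(j)\le-\delta\sum_{i<j}v(Y_i,Y_{i+1})\le-\delta\Lambda a(j)+2\ell^{-1/40}+\ell^C\beta_x(j).
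\]
Finally $\delta\Lambda\ge\capa(F)-C\ell^{-1/30}$ by Lemma~\ref{lem:bridge}, and $a(j)\le2u\le C\log N$.
\end{proof}

Let $\Omega_1$ be the event on which the conclusions of Lemmas~\ref{lem:occ} and~\ref{lem:point} hold. Define $\tau_x$ as the largest $j\le T$ with $\CE_x(j)\le\ell^{-C_2}$, so that $\{\tau_x>j\}\in\CF_j$. By \eqref{eq:beta}, we can fix $C_2$ so large that on $\Omega_1$, for $j\le\tau_x$ and $F\in\mathcal N_x$,
\begin{equation}\label{eq:alive}
\Xi_x(j)\lesssim1,\qquad p_F(j)\le(1+3\ell^{-1/50})e^{-\capa(F)a(j)}.
\end{equation}
Put $\chi_x=\min\{1,\CE_x(T)\}^{1/2}$. On $\Omega_1$, \eqref{eq:beta} and Lemma~\ref{lem:occ} also give
\begin{equation}\label{eq:chi}
\beta_x(\tau_x)+1\{\tau_x<T\}\lesssim\chi_x,\qquad\chi_x\beta_x(T)+\chi_x^2\,\Xi_x(T)\lesssim\CE_x(T).
\end{equation}

\subsection{Proof of Proposition \ref{prop:key}}
Let $w_x(j)=p_x(j)e^{a(j)/g_0}$. On $\Omega_1$ we have $w_x(j)\le2$ for $j\le\tau_x$. We always have $w_x(j)\le p^{-2}$ for $j\le T$, so the functions to which we apply Lemma~\ref{lem:mart} below are bounded by $N^C$.

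\smallskip\noindent\emph{Each $w_x$ is nearly a martingale.} Put
\[
\phi_x=g_0^{-1}g_N(\delta_x-\nu_B)=g_0^{-1}G(K\delta_x-k),\qquad f_x=1-\phi_x.
\]
The bounds of Lemma~\ref{lem:corr} apply to $\phi_x$. Also $|f_x(x)|\le Cr^{2-d}$ by \eqref{eq:gN}. The cancellation on which the proof rests is
\begin{equation}\label{eq:cancel}
\sum_{x\in B}\phi_x=0.
\end{equation}
Let $\tilde f_x(y)=\E_y[q_x(y,Y_1)f_x(Y_1)]=\E_y[f_x(X_\ell);H_x>\ell]$, and define
\[
\xi_x(y,y')=e^{k(y)/g_0}\big(q_x(y,y')f_x(y')-\tilde f_x(y)\big),\qquad\vartheta_x(y)=e^{k(y)/g_0}\tilde f_x(y)-f_x(y).
\]
Then $\E_y\xi_x(y,Y_1)=0$ and
\begin{equation}\label{eq:ito}
w_x(j+1)f_x(Y_{j+1})-w_x(j)f_x(Y_j)=w_x(j)\big(\xi_x(Y_j,Y_{j+1})+\vartheta_x(Y_j)\big).
\end{equation}
If $|y-x|>\ell$, then $\xi_x(y,y')=e^{k(y)/g_0}(P^\ell\phi_x(y)-\phi_x(y'))$. For other $y$, both sides are $\lesssim1$ in modulus. So Lemma~\ref{lem:corr} and \eqref{eq:cancel} give
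\begin{equation}\label{eq:xi}
|\xi_x(y,y')|\lesssim\rho_x(y),\qquad\Big|\sum_{x\in B}\xi_x(y,y')\Big|\lesssim\omega(y).
\end{equation}
Off $x$ we have $Pf_x=f_x-\nu_B/g_0$. By optional stopping at time $\ell\wedge H_x$,
\[
\big|\tilde f_x(y)-f_x(y)+k(y)/g_0\big|\lesssim r^{2-d}1\{|y-x|\le\ell\}.
\]
Expanding the exponential in $\vartheta_x$, we obtain
\[
|\vartheta_x(y)|\lesssim k(y)^2+k(y)\br{y-x}^{2-d}+r^{2-d}1\{|y-x|\le\ell\}.
\]
Summation over dyadic shells then gives $\sum_{i<j}|\vartheta_x(Y_i)|\lesssim r^{2-d}\,\Xi_x(j)$. Put
\[
M_x(j)=\sum_{i<j\wedge\tau_x}w_x(i)\xi_x(Y_i,Y_{i+1}).
\]
By \eqref{eq:ito} and \eqref{eq:alive}, on $\Omega_1$ and for $j\le\tau_x$,
\begin{equation}\label{eq:wM}
|w_x(j)-1-M_x(j)|\lesssim r^{2-d}+\br{Y_0-x}^{2-d}+\br{Y_j-x}^{2-d}.
\end{equation}
In particular $|M_x(j)|\lesssim1$ for all $j\le m$.

\smallskip\noindent\emph{The increments of the sum.} We have $\sum_{x\in B}M_x(m)=\sum_{j<T}D_j(Y_{j+1})$, where
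\[
D_j(y')=\sum_{x:\,\tau_x>j}w_x(j)\xi_x(Y_j,y').
\]
Let $\Gamma_j(y,y')=\sum_{x\in B}M_x(j)\xi_x(y,y')$. On $\Omega_1$, replace $w_x(j)$ in $D_j$ by $1+M_x(j)$. By \eqref{eq:wM}, \eqref{eq:sum1} and \eqref{eq:sum2}, the error is $\lesssim\omega(Y_j)$. Then add and subtract the terms with $\tau_x\le j$, and use \eqref{eq:xi} and \eqref{eq:chi}. For $j<T$ this gives
\begin{equation}\label{eq:D}
|D_j(y')|\lesssim\omega(Y_j)+|\Gamma_j(Y_j,y')|+\sum_{x\in B}\chi_x\rho_x(Y_j).
\end{equation}

For each fixed pair $(y,y')$, Lemma~\ref{lem:mart} applies to $\Gamma_j(y,y')$, whose $i$-th increment is
\[
\sum_{x:\,\tau_x>i}w_x(i)\,\xi_x(y,y')\,\xi_x(Y_i,Y_{i+1}).
\]
So there is an event $\Omega_2\subset\Omega_1$ of overwhelming probability on which, for all $j,y,y'$,
\[
|\Gamma_j(y,y')|\lesssim\sum_{x\in B}\rho_x(y)\beta_x(\tau_x)+\Big(n^{-2}+\sum_{x,x'\in B}\rho_x(y)\rho_{x'}(y)\sum_{i<\tau_x\wedge\tau_{x'}}\rho_x(Y_i)\rho_{x'}(Y_i)\Big)^{1/2}.
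\]
The last term is $\lesssim\sigma\omega(y)$, by \eqref{eq:shell}, \eqref{eq:alive}, \eqref{eq:sum2} and $\omega\ge1/n$. With \eqref{eq:chi} and \eqref{eq:D}, we conclude that on $\Omega_2$, for $j<T$,
\[
\|D_j\|\lesssim\sigma\omega(Y_j)+\sum_{x\in B}\chi_x\rho_x(Y_j).
\]

\smallskip\noindent\emph{The sum.} Let $\CE=\sum_{x\in B}\CE_x(m)$. On $\Omega_2$, the last bound and \eqref{eq:chi} give
\[
\sum_{j<T}b_j\|D_j\|\lesssim\sigma\sum_{j<m}b_j\omega(Y_j)+\CE.
\]
By Cauchy--Schwarz and \eqref{eq:sum1}, $(\sum_x\chi_x\rho_x)^2\lesssim r\sum_x\chi_x^2\rho_x$. So \eqref{eq:shell} and \eqref{eq:chi} also give
\[
\sum_{j<T}\|D_j\|^2\lesssim\sigma^2\sum_{j<m}\omega(Y_j)+r^2\CE.
\]
Let $\Omega_3\subset\Omega_2$ be the event on which Lemma~\ref{lem:mart} also holds for $(D_j)$. By \eqref{eq:EE}, $\EQ\CE\lesssim r^{d+2}\eta$. By \eqref{eq:inv} and Cauchy--Schwarz, $\EQ\sum_j\omega(Y_j)\lesssim r^d$ and $\EQ\sum_jb_j\omega(Y_j)\lesssim r^d\sqrt\eta$. Therefore
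\begin{equation}\label{eq:Msum}
\EQ\Big[\Big|\sum_{x\in B}M_x(m)\Big|;\ \Omega_3\Big]\lesssim\sigma r^d\sqrt\eta+r^{d+2}\eta+\sigma r^{d/2}+r^{2+d/2}\sqrt\eta.
\end{equation}

\smallskip\noindent\emph{Conclusion.} Let $\CG_B=\Omega_3\cap\{T=m\}$, and on this event let $B'=\{x\in B:\tau_x=m\}$. Part (a) follows from Lemma~\ref{lem:T}, and (b) from \eqref{eq:alive}. If $\eta=0$, all the $b_i$ vanish, which gives (d). For (c), use \eqref{eq:wM} when $x\in B'$, and $|1+M_x(m)|\lesssim1\lesssim\CE_x(m)$ when $x\in B\setminus B'$. On $\CG_B$ this yields
\[
\Big||B|-\sum_{x\in B'}w_x(m)\Big|\lesssim\Big|\sum_{x\in B}M_x(m)\Big|+r^2+\CE.
\]
Divide by $|B|\ge cr^d$ and apply \eqref{eq:Msum}. Since $r^{2-d/2}\le\sigma$ and $\sigma r^{-d/2}\le r^{-d/2}+r^{2-d}$, we obtain (c).\qed

\section{Shorter times via tiling}\label{sec:tiling}

We now drop \eqref{eq:poly}. Let $W_R(L)$ be the probability that the walk on $\Z^d$ from $0$ visits all of $\{0,\dots,R-1\}^d$ by time $L$ and is at $0$ at time $L$. By projection,
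\begin{equation}\label{eq:proj}
W_R(L)\le\P(\frC_R\le L).
\end{equation}

\subsection{Cutting and gluing}

\begin{lemma}\label{lem:tile}
Let $4\le R\le N$.
\begin{enumerate}
\item[(i)] If $J=\lceil N/R\rceil^d$, then for all $L_1,\dots,L_J$,
\[
\P\Big(\frC_N\le\sum_{i\le J}(L_i+R)\Big)\ge\prod_{i\le J}(2d)^{-R}W_R(L_i).
\]
\item[(ii)] If $J=\lfloor N/R\rfloor^d$ and $u\ge1$, there are $L_1,\dots,L_J$ with $\sum_iL_i\le(u+C/R)n$ and
\[
\P(\frC_N\le un)\le\exp\Big(Cun\frac{\log R}R\Big)\prod_{i\le J}W_R(L_i).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Arrange $J$ cubes of side $R$ into one large cube of $\Z^d$, and order them so that consecutive ones are adjacent. Ask the walk to cover each cube by a closed path based at its corner, and then to go straight to the next corner. The projection of such a walk covers $\T_N$.

(ii) Let $t=\lfloor un\rfloor$. Cut each coordinate circle in $\lceil N/R\rceil$ places, so that $\T_N$ splits into $J$ cubes of side $R$ and some smaller boxes. A proportion at most $2/R$ of the edges is cut. So every covering path of length $t$ has a translate with at most $2t/R$ steps along cut edges. At the cost of a factor $n$, we count only such paths.

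The \emph{frame} of a path records its two endpoints, and the times and oriented edges of its cut steps. Given the current box, the next cut edge can be chosen in at most $2dR^d$ ways. The number of frames is thus at most
\[
n^2\sum_{M\le2t/R}\binom tM(2dR^d)^M\le\exp\Big(Ct\frac{\log R}R\Big).
\]
Fix a frame. To specify a covering path is to choose, separately in each box, segments with prescribed endpoints and lengths that together cover the box. Let $t_i$ be their total length in box $i$, so that $\sum_it_i\le t$. A smaller box allows at most $(2d)^{t_i}$ choices.

In a full cube, all endpoints of segments but at most two lie on its boundary. Take a tree in the cube, with at most $CR^{d-1}$ edges, that contains the boundary and all the endpoints. Form a multigraph from this tree and one abstract edge for each segment. Pair up its vertices of odd degree, and add the sum modulo $2$ of the tree paths joining the pairs. All degrees are now even, and each tree edge occurs at most twice. Fix an Euler circuit based at the corner; it depends only on the frame.

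Substituting the segments into this circuit is an injective operation. It produces a closed path covering the cube, of a fixed length $L_i\le t_i+CR^{d-1}$. So the cube allows at most $(2d)^{L_i}W_R(L_i)$ choices. The frame therefore carries at most $(2d)^{t+Cn/R}\prod_{i\le J}W_R(L_i)$ covering paths. Take the frame for which this bound is largest, and divide by the total number $n(2d)^t$ of paths.
\end{proof}

Write $I_N(u)=-N^{-d}\log\P(\frC_N\le uN^d)$. This function is nonincreasing. It is at most $\log2d$ for $u\ge1$, because $\T_N$ has a Hamiltonian path. By (ii) with $N=R$, for each $v\ge1$ there is $L(v)$ with
\begin{equation}\label{eq:Lv}
L(v)\le(v+C/R)R^d,\qquad-R^{-d}\log W_R(L(v))\le I_R(v)+Cv\frac{\log R}R.
\end{equation}

\subsection{End of the proof of Theorem \ref{thm:main}}
If $p\le N^{-1/9}$, the theorem is \eqref{eq:goal}. (Here $N$ is large, since $u_0\le2g_0\log N^d$.) Suppose then that $p>N^{-1/9}$, and take $R=\lceil p^{-4}\rceil$, so that $R/N\le2p^5$. For $v\in[u/2,2u]$, the torus $\T_R$ at time $vR^d$ satisfies \eqref{eq:poly}, and $R^{-d}\le e^{-\kappa v/g_0}$. Hence, on this interval,
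\[
\Psi_-(v)\le I_R(v)\le\Psi_+(v),\qquad\text{where}\quad\Psi_\pm(v)=e^{-v/g_0}-(d\mp Ce^{-cv})e^{-\kappa v/g_0}.
\]

Apply Lemma~\ref{lem:tile}(i) with every $L_i$ equal to $L(u-p^2)$. The total time is at most
\[
n(1+R/N)^d(u-p^2+C/R)\le un.
\]
So \eqref{eq:Lv} gives $I_N(u)\le\Psi_+(u)+O(p^3)$.

For the other direction, let $\Theta$ be the tangent line to $\Psi_-$ at $u$. It is decreasing, and we claim that $I_R\ge\Theta$ on $[0,\infty)$. On $[u/2,2u]$ this follows from the convexity of $\Psi_-$. Beyond $2u$ the line is negative. Below $u/2$ it is at most $Cup\le\Psi_-(u/2)\le I_R(u/2)$.

Now take $L_1,\dots,L_J$ from Lemma~\ref{lem:tile}(ii). Since $JR^d/n\ge1-Cp^5$, the numbers $L_i/R^d$ have average at most $u+p^2$. By \eqref{eq:proj},
\[
I_N(u)\ge\frac{R^d}n\sum_{i\le J}\Theta(L_i/R^d)-Cu\frac{\log R}R\ge\Psi_-(u)-O(p^3).
\]
As $\kappa<2$, the two bounds prove the theorem.\qed

\subsection{Proof of Theorem \ref{thm:linear}}
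Let $\overline I=\limsup_NI_N$ and $\underline I=\liminf_NI_N$. Fix $u_1,u_2\ge1$, $s\in[0,1]$ and $v>su_1+(1-s)u_2$. Apply Lemma~\ref{lem:tile}(i) with $L_i=L(u_1)$ for $\lfloor sJ\rfloor$ of the cubes and $L_i=L(u_2)$ for the rest. Letting $N\to\infty$, we get for all large $R$
\[
\overline I(v)\le sI_R(u_1)+(1-s)I_R(u_2)+C(u_1+u_2)\frac{\log R}R.
\]
Letting $R\to\infty$ shows that the right-hand limit $I(u)=\overline I(u+)$ is convex, hence continuous on $(1,\infty)$. Taking $s=1$ and $R\to\infty$ along a subsequence shows that $I(u)\le\underline I(u)$. For $1<u'<u$ we thus have
\[
I(u)\le\underline I(u)\le\overline I(u)\le I(u'),
\]
and the limit exists by continuity. Its expansion follows from Theorem~\ref{thm:main} with $u$ fixed. In particular $I$ is positive for large $u$, hence for all $u>1$. A positive convex function that tends to zero is strictly decreasing.\qed

\end{document}
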